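\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dS}{\mathbf{dS}^2}
\newcommand{\RP}{\R\mathbf{P}^1}
\newcommand{\Fa}{\mathcal{F}_\alpha}
\newcommand{\Fb}{\mathcal{F}_\beta}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\newcommand{\PSLt}{\widetilde{\mathrm{PSL}}_2(\R)}
\newcommand{\oo}{\mathsf{o}}
\newcommand{\ld}{\mathsf{d}}
\newcommand{\lf}{\mathsf{l}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\hol}{hol}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
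\newtheorem{fact}[definition]{Fact}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}

\title[Uniformization of pseudo-Anosov bi-foliations]{Uniformization of pseudo-Anosov bi-foliations by singular de-Sitter metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every pseudo-Anosov homeomorphism is an isometry of a de-Sitter metric with conical singularities, whose lightlike foliations are its stable and unstable foliations. The cone angles can be prescribed, subject to a homological condition which is necessary and sufficient. The metric is found by maximizing the sum of the entropy and of half a linking number. We deduce that, for orientable foliations, the extreme values of this linking number give boundary slopes, and that every contact Anosov flow in dimension three is transversely de-Sitter outside of one closed orbit.
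\end{abstract}

\maketitle

\section{Introduction}

A Lorentzian conformal class on an oriented surface amounts to a pair of transverse foliations, the lightlike ones. The uniformization problem asks whether a given bi-foliation is, up to homeomorphism, the lightlike bi-foliation of a metric of constant curvature. On a closed surface, non-zero curvature requires singularities. Mion-Mouton \cite{MM} introduced the corresponding \emph{singular de-Sitter surfaces} and solved the problem on the torus with one singularity: a minimal bi-foliation carries exactly one such metric of each positive angle.

His proof rests on the monotonicity of rotation numbers in one-parameter families. He points out that the analytic method of Troyanov \cite{Tro}, which handles every genus in the Riemannian case, is hard to transpose because the Lorentzian Laplacian is hyperbolic. He also singles out the foliations of pseudo-Anosov maps as particularly interesting examples in higher genus \cite[\S4.1]{MM}.

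This paper has two aims. The first is to uniformize these pseudo-Anosov bi-foliations, in every genus and with any number of singularities, by a variational principle which replaces Troyanov's. The second is to draw consequences for three-manifolds and their Anosov flows.

\subsection{Singular de-Sitter surfaces of any genus}
The de-Sitter space $\dS$ is the complement of the diagonal in $\RP\times\RP$, with its metric of curvature $1$ invariant by $\mathrm{PGL}_2(\R)$. The two lightlike lines through a point bound four quadrants. A conical singularity \emph{with $k$ prongs and of angle $\theta\in\R$} is obtained by chaining $2k$ quadrants, and closing the chain with a boost of parameter $\theta$ (Definition \ref{def-cone}). The case $k=2$ is the standard singularity of \cite{MM}; singularities of higher degree appear in \cite{BBS}. The lightlike foliations have a $k$-pronged singularity at such a point, so that all genera occur.

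\subsection{Uniformization of pseudo-Anosov bi-foliations}
Let $\varphi$ be an orientation-preserving pseudo-Anosov homeomorphism of a closed oriented surface $S$, with unstable and stable foliations $(\Fa,\Fb)$. Let $\Sigma\neq\varnothing$ be a finite invariant set containing their singularities, and $M_\varphi$ be the mapping torus.

Every invariant signed measure $\kappa$ has a class $[\kappa]\in\mathrm{H}_1(M_\varphi,\R)$, its asymptotic cycle. For the counting measure of a periodic orbit, this is the class of the closed orbit of the suspension flow. The classes of positive measures form Fried's polyhedral cone $\mathcal{C}_\varphi$ of homology directions \cite{Fr82}. We identify an invariant function $\theta\colon\Sigma\to\R$ with the signed measure $\sum_p\theta_p\delta_p$.

\begin{theoremintro}\label{thmA}
For an invariant function $\theta\colon\Sigma\to\R$, the following are equivalent.
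\begin{enumerate}
\item There is a singular $\dS$-structure on $(S,\Sigma)$, of lightlike bi-foliation $(\Fa,\Fb)$ and of angle $\theta_p$ at each $p\in\Sigma$, for which $\varphi$ is an isometry.
\item The class $[\theta]$ lies in the relative interior of $\mathcal{C}_\varphi$.
\end{enumerate}
If $1$ is not an eigenvalue of $\varphi$ on $\mathrm{H}_1(S,\R)$, the second condition reads $\sum_p\theta_p>0$.
\end{theoremintro}

The angles may be arbitrarily large and of both signs. Condition (2) can always be met after adding periodic orbits to $\Sigma$. Hence every pseudo-Anosov map is an isometry of a de-Sitter surface, as every mapping class of finite order is an isometry of a hyperbolic surface. When $M_\varphi$ is hyperbolic and there are no one-pronged singularities, $\mathcal{C}_\varphi$ is dual to Thurston's fibered cone \cite{Fr82,FLP}. The only obstruction then comes from the Thurston norm.

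\subsection{A variational principle}
A Lorentzian metric is determined by its lightlike bi-foliation and its area measure, so the unknown of Theorem \ref{thmA} is an invariant measure $\mu$. We denote by $H(\mu)=\mu(S)\,h(\mu/\mu(S))$ its non-normalized entropy. We show in Proposition \ref{prop-link} that the linking number of closed orbits in $M_\varphi$ extends continuously to a symmetric bilinear form $\lk$ on null-homologous invariant signed measures.

\begin{theoremintro}\label{thmB}
Let $[\theta]$ lie in the relative interior of $\mathcal{C}_\varphi$. Among positive invariant measures with $[\mu]=[\theta]$, the functional
\[
\mathcal{E}_\theta(\mu)=H(\mu)+\tfrac12\lk(\mu-\theta,\mu-\theta)
\]
attains its maximum. Every maximizer is the area measure of a structure as in Theorem \ref{thmA}.(1). If $\ell_p$ is the exponential rate at which $\varphi$ expands the $\alpha$-leaves at $p$ in this structure, then
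\begin{equation}\label{eq-mult}
\sum_{p\in\Sigma}\theta_p\ell_p=H(\mu)+\lk(\mu-\theta,\mu-\theta).
\end{equation}
\end{theoremintro}

\subsection{Connection with three-manifolds and Anosov flows}
An invariant $\dS$-structure has a holonomy representation, defined on the fundamental group of the punctured mapping torus. Formula \eqref{eq-mult} lets us follow these representations all the way to infinity in the character variety.

Let $p\in\Sigma$ be a fixed point, and $N$ be the complement in $M_\varphi$ of an open tubular neighbourhood of its orbit. We use the basis $(\ld,\lf)$ of $\mathrm{H}_1(\partial N,\mathbb{Q})$ in which $\lf$ is the oriented boundary of the fiber, and $\ld$ is the degeneracy class. The latter is the curve traced by the suspension of a prong of $p$, divided by the period of that prong.

\begin{theoremintro}\label{thmC}
Assume that $\Fa$ is orientable and that $1$ is not an eigenvalue of $\varphi$ on $\mathrm{H}_1(S,\R)$. Let $q_-\leq0\leq q_+$ be the minimum and the maximum of $Q(\nu)=\lk(\nu-\delta_p,\nu-\delta_p)$ over invariant probability measures.
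\begin{enumerate}
\item The numbers $q_\pm$ are distinct and rational, and $\ld+q_\pm\lf$ are boundary slopes of essential surfaces of $N$.
\item Assume that $\varphi$ preserves the orientation of $\Fa$. For every rational $q\notin[q_-,q_+]$, the fundamental group of the Dehn filling of $N$ along $\ld+q\lf$ has a representation into $\PSLt$ whose projection to $\PSL$ is irreducible.
\end{enumerate}
\end{theoremintro}

This applies to every hyperbolic fibered knot in $\mathbf{S}^3$ whose monodromy has orientable foliations. For the figure-eight knot, $\ld$ is the meridian and the boundary slopes are $0,\pm4$ \cite{Thu}. Thus $q_\pm=\pm\frac14$, and we recover the known interval $]-4,4[$ of surgery coefficients.

The representations of small angle belong to a well understood circle of ideas. Deformations of the reducible representation given by the dilatation are studied in \cite{HPS,Koz}, and such deformations are used in \cite{CD,Gao} to treat slopes close to $\lf$. For punctured torus bundles, Danciger \cite{Dan} describes unbounded curves of real solutions of Thurston's gluing equations. To our knowledge, neither a global statement in higher genus nor the relation between linking and boundary slopes was known. The left-orderability of the fillings in (2) is already contained in the work of Zung \cite{Zun}, who does not use representations into $\PSLt$.

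A \emph{transverse $\dS$-structure} for a pseudo-Anosov flow is an atlas of charts from its local orbit spaces to $\dS$, with transitions in $\mathrm{PGL}_2(\R)$, sending the weak foliations to the lightlike ones. Anosov flows having one on the whole manifold are essentially the geodesic flows \cite{Ba98}. Removing few orbits changes the picture completely.

\begin{theoremintro}\label{thmD}
A transitive pseudo-Anosov flow on a closed oriented three-manifold has a transverse $\dS$-structure outside of finitely many closed orbits. For a skewed $\R$-covered Anosov flow, and in particular for a contact Anosov flow, one closed orbit suffices.
\end{theoremintro}

\subsection{Methods and strategy of the proofs}
In lightlike coordinates, an area measure $\mu=W\,dx\,dy$ has curvature $1$ and angles $\theta$ when it solves the Liouville equation $\partial_x\partial_y\log W=\theta-\mu$. We cannot solve it in given coordinates, because the smooth structure is one of the unknowns. However, the equation still makes sense when $dx$ and $dy$ are arbitrary measures without atoms.

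Equilibrium states of $\varphi$ have precisely such a local product form. For an invariant signed measure $\kappa$, the linear form $\lk(\kappa,\cdot)$ is given by a potential, and we prove that the equilibrium state of this potential satisfies $\partial_x\partial_y\log W=-\kappa$. The Liouville equation therefore says that $\mu$ is the equilibrium state of $\lk(\mu-\theta,\cdot)$. This is the Euler--Lagrange equation of $\mathcal{E}_\theta$. Compactness comes for free from the space of invariant measures, and regularity from the thermodynamic formalism.

Several ideas are borrowed. Maximizing entropy plus a quadratic energy to solve the elliptic Liouville equation is the mean-field theory of vortices \cite{CLMP,Kie}. Starr \cite{Sta} found the hyperbolic Liouville equation on a square in the Mallows model of random permutations, whose energy counts inversions as our kernel \eqref{eq-kernel} does. Non-linear equilibrium states are studied in \cite{BKL}, and smooth structures are built from equilibrium states in \cite{Caw}. Computing linking numbers from a Markov partition goes back to \cite{BW}. Linking forms of invariant measures appear in \cite{Ghy,CS}, and Marty \cite{Mar} proved the analogue of Proposition \ref{prop-link} for Anosov flows.

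\subsection{Perspectives on rigidity and renormalization}
We prove no uniqueness statement, and we only treat bi-foliations which are invariant by a pseudo-Anosov map. When $S$ is a torus and $\Sigma$ is a point, the structure is unique by \cite[Theorem A]{MM}, and Theorem \ref{thmB} characterizes it as the only maximizer of $\mathcal{E}_\theta$.

In the structures of Theorem \ref{thmA}, the first-return map of $\Fb$ to an initial segment of an $\alpha$-prong is a piecewise M\"obius interval exchange. A power of $\varphi$ conjugates it to the map that it induces on a shorter segment. We thus obtain periodic points of renormalization, with no smallness assumption on the breaks. We refer to \cite{GK} for the relation between renormalization and character varieties, and to \cite{GGY} for recent hyperbolicity results.

\subsection{Organization of the paper}
Section \ref{sec-dS} defines singular de-Sitter surfaces and recognizes their area measures. The linking form is built in Section \ref{sec-link}. Section \ref{sec-gibbs} turns equilibrium states into de-Sitter metrics. Theorems \ref{thmA} and \ref{thmB} are proved in Section \ref{sec-exist}, and Theorems \ref{thmC} and \ref{thmD} in Section \ref{sec-3d}. Appendix \ref{app} states the results of thermodynamic formalism that we use.

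\subsection*{Notation and standing assumptions}
We allow one-pronged singularities, and linear Anosov maps of the torus. Outside of $\Sigma$ we use the positively oriented flat coordinates $(x,y)$, defined up to translation and a common sign, in which $\Fa$ is horizontal, $\Fb$ is vertical and $\varphi$ has linear part $\pm\mathrm{diag}(\lambda,\lambda^{-1})$, $\lambda>1$. \emph{Rectangles} are closed, have horizontal and vertical sides, and have an embedded interior avoiding $\Sigma$.

A \emph{prong} is a half-leaf issuing from $\Sigma$. Prongs are dense, no leaf is closed, and no leaf joins two points of $\Sigma$ \cite{FLP}. A point is \emph{generic} if it lies on no prong. We orient $M_\varphi=S\times[0,1]/(z,1)\sim(\varphi z,0)$ as a product. Measures are finite, and positive unless they are called signed. Chains have real coefficients.

\section{Singular de-Sitter surfaces}\label{sec-dS}

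\subsection{The de-Sitter space}
We follow the normalizations of \cite{MM}. In affine coordinates $(X,Y)$, the metric of $\dS$ is $4\,dX\,dY/(X-Y)^2$ and its area form is $2\,dX\,dY/(X-Y)^2$. The $\alpha$-leaves are the lines $Y=\mathrm{const}$, and the $\beta$-leaves are the lines $X=\mathrm{const}$. The group $G=\mathrm{PGL}_2(\R)$ acts diagonally, and preserves the metric, the orientation and each foliation. Elements outside of $\PSL$ reverse the orientation of both foliations.

Near $\oo=(\infty,0)$ we use the coordinates $s=-2/X$ and $t=Y$. The area form becomes $ds\,dt/(1+st/2)^2$, so that
\begin{equation}\label{eq-area}
\mathrm{area}([0,s]\times[0,t])=2\log(1+st/2).
\end{equation}
Every lightlike rectangle of $\dS$ has this form up to $\PSL$. The stabilizer of $\oo$ in $G$ consists of the maps $\pm a^r$, where $a^r(s,t)=(e^{-r}s,e^rt)$ and $-1$ stands for $(s,t)\mapsto(-s,-t)$.

\subsection{Conical singularities}
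\begin{definition}\label{def-cone}
Let $Q_0,\dots,Q_{2k-1}$ be copies of the closed quadrants at $\oo$, in the order in which they are met when turning positively from the ray $\{s\geq0,\,t=0\}$. Glue $Q_j$ to $Q_{j+1}$ by the identity, and the first side of $Q_0$ to the last side of $Q_{2k-1}$ by $(-1)^ka^\theta$. The result is the \emph{cone with $k$ prongs and of angle $\theta$}.

A \emph{singular $\dS$-structure} on $(S,\Sigma)$ is a $(G,\dS)$-structure on $S\setminus\Sigma$, with orientation-preserving charts, which near each point of $\Sigma$ is isomorphic to such a cone near its vertex.
\end{definition}

The angle can be read on the area measure $\mu$. Let $R_j\subset Q_j$ be small rectangles with a corner at the vertex, consecutive ones sharing a full side. If $r_j,r_{j+1}$ are the lengths of the sides of $R_j$ in the coordinates $(s,t)$, then $\mu(R_j)\sim r_jr_{j+1}$ and $r_{2k}=e^{-\theta}r_0$. As the rectangles shrink, we therefore have
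\begin{equation}\label{eq-angle}
\theta=\lim\sum_{j=0}^{2k-1}(-1)^j\log\mu(R_j).
\end{equation}
If $\varphi$ is an isometry and $\varphi^n$ fixes every prong of $p$, then $\varphi^n$ acts on all the quadrants at $p$ by the same element $a^{-n\ell_p}$. This defines the rate $\ell_p$ of Theorem \ref{thmB}.

\subsection{Recognizing an area measure}
The \emph{mixed increment} of a function $F$ on the rectangle $[x,x']\times[y,y']$ is $F(x',y')-F(x,y')-F(x',y)+F(x,y)$.

\begin{lemma}\label{lem-chart}
Let $\mu=W\,\sigma\otimes\tau$ be a measure on a rectangle $I\times J$, where $\sigma,\tau$ have full support and no atoms, and $\log W$ is bounded. Assume that, apart from countably many values of $x$ and $y$, the mixed increment of $\log W$ on every subrectangle $R$ equals $-\mu(R)$. Then there is an embedding $(x,y)\mapsto(X(x),Y(y))$ of $I\times J$ in $\dS$, increasing in each variable, which sends $\mu$ to the area measure. It is unique up to $\PSL$.
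\end{lemma}

\begin{proof}
Let $(x_0,y_0)$ be the lower left corner and $A(x,y)=\mu([x_0,x]\times[y_0,y])$. The mixed increments of $\log W+A$ vanish, so this function is almost everywhere of the form $u(x)+v(y)$ with $u,v$ bounded. The functions $s=\int_{x_0}^xe^u\,d\sigma$ and $t=\int_{y_0}^ye^v\,d\tau$ are continuous and strictly increasing. In these coordinates,
\[
A(s,t)=\int_0^s\!\!\int_0^te^{-A}.
\]
By Gronwall's lemma this equation has only one non-negative continuous solution, and $2\log(1+st/2)$ is one. By \eqref{eq-area}, $(s,t)$ is the desired embedding.

Conversely, normalize any such embedding so that $(x_0,y_0)$ is sent to $\oo$. Then $s(x)t(y)=2(e^{A(x,y)/2}-1)$, which determines $(s,t)$ up to some $a^r$.
\end{proof}

\section{The linking form of a pseudo-Anosov map}\label{sec-link}

\subsection{A Markov partition adapted to $\Sigma$}
We recall a classical construction \cite{FLP}.

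\begin{lemma}
There are unions $\partial_\alpha$, $\partial_\beta$ of non-trivial compact initial segments of all the $\alpha$-prongs, respectively $\beta$-prongs, which cut $S$ into finitely many rectangles, and satisfy $\varphi^{-1}\partial_\alpha\subset\partial_\alpha$ and $\varphi\partial_\beta\subset\partial_\beta$.
\end{lemma}

\begin{proof}
Take the initial segments of length $\varepsilon$ of the $\alpha$-prongs, with $\varepsilon$ chosen so that none ends on a $\beta$-prong. Follow each $\beta$-prong until it first returns to these segments, to obtain $\partial_\beta$. Then extend each horizontal segment until it next meets $\partial_\beta$, to obtain $\partial_\alpha$. The inclusions follow because $\varphi$ expands horizontal lengths. Every segment ends in the interior of a transverse one, so all corners of the complementary regions are right angles. Since no leaf is closed, the Euclidean Gau\ss--Bonnet formula shows that these regions are rectangles.
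\end{proof}

We call them \emph{Markov rectangles}, and fix coordinates $(x,y)$ on each of them. The set $\varphi^{-1}\partial_\beta$ cuts them into vertical \emph{strips}, and $\varphi$ maps each strip onto a full horizontal band of a Markov rectangle. Strips are thus the edges of a directed graph whose vertices are the Markov rectangles. Its bi-infinite paths $\omega=(\omega_n)_{n\in\Z}$ form a mixing subshift of finite type $\Omega$, whose shift is again denoted by $\varphi$.

A path $\omega$ codes a point $z(\omega)=(x,y)$ of the strip $\omega_0$. The abscissa is determined by $(\omega_n)_{n\geq0}$ and the height by $(\omega_n)_{n<0}$. Generic points have a unique code, with which we identify them. The codes of a point of $\Sigma$ correspond to its quadrants; we call them \emph{corners}.

Orbits on prongs converge to $\Sigma$ in the past or in the future. By Poincar\'e recurrence, invariant measures on $\Omega$ are thus carried by generic points and corners. Every invariant measure on $S$ lifts to $\Omega$ with the same entropy, uniquely up to the distribution of the atoms on $\Sigma$ among the corners. We work on $\Omega$, and fix an invariant lift of $\theta$.

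The \emph{weights} $w(\kappa)$ of an invariant signed measure are the masses of the cylinders $\{\omega_0=e\}$. They range over the cycle space of the graph. This space is spanned by the weights of the periodic orbits outside of any given finite family. Indeed, the weights of a closed path $a$ are the difference of those of $ab$ and $b$, for any long closed path $b$ with the same base vertex.

If $\omega_0\neq\omega'_0$ are strips of the same Markov rectangle, we set
\begin{equation}\label{eq-kernel}
\Lambda(\omega,\omega')=-\tfrac14\sgn(x-x')\sgn(y-y'),
\end{equation}
where $\sgn(x-x')$ is read on the order of the two strips. Otherwise $\Lambda(\omega,\omega')=0$. This kernel is symmetric. It is continuous outside of the closed set $\mathcal{N}$ of pairs lying in different strips of one rectangle, at the same height.

\begin{fact}\label{fact-null}
The set $\mathcal{N}$ is negligible for every product of two invariant measures.
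\end{fact}

\begin{proof}
If a pair of $\mathcal{N}$ codes two distinct points of $S$, their past orbits are asymptotic, so the pair is not recurrent. If it codes a single point, this point is not generic. The two codes are not both corners, since no leaf joins $\Sigma$ to itself.
\end{proof}

A corner $\omega'$ has an extreme height. Outside of $\mathcal{N}$, the function $\Lambda(\omega',\cdot)$ is therefore constant on each strip.

\subsection{Seifert chains}
We identify a $2$-chain $D$ of $S$ with its multiplicity function. Intersection numbers are normalized so that $\partial D\cdot\gamma=D(z')-D(z)$ for a path $\gamma$ from $z$ to $z'$.

For $\omega\in\Omega$, there are two paths from $\Sigma$ to $z(\omega)$ which follow a $\beta$-prong up to a vertical side of the Markov rectangle of $\omega$, and then run horizontally inside this rectangle. Let $c_\omega$ be their average. Then $\partial c_\omega=z(\omega)-b_{\omega_0}$, where the $0$-chain $b_{\omega_0}$ is supported on $\Sigma$ and has mass $1$.

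\begin{lemma}\label{lem-chain}
For each strip $e$ there is a $1$-chain $\zeta_e$ of $\partial_\alpha\cup\varphi^{-1}\partial_\beta$ such that, for all $\omega$,
\[
c_\omega-\varphi^{-1}c_{\varphi\omega}=\partial\big(\Lambda(\omega,\cdot)\big)+\zeta_{\omega_0}.
\]
\end{lemma}

\begin{proof}
Let $h_e(y)$ be the path which follows a $\beta$-prong from $\Sigma$ to the left side of $e$, crosses $e$ at height $y$, and returns to $\Sigma$ along a $\beta$-prong. Let $\bar h_e$ be the average of these paths at the two extreme heights. Then $h_e(y)-\bar h_e$ is the boundary of the function equal to $\frac12\sgn(y'-y)$ at $(x',y')\in e$, and to zero elsewhere.

The chain $\varphi^{-1}c_{\varphi\omega}$ is the average of the two paths reaching $z(\omega)$ from the sides of the strip $\omega_0$. Hence $c_\omega-\varphi^{-1}c_{\varphi\omega}=\frac12\sum_e\varepsilon_eh_e(y)$. The sum is over the other strips of the rectangle, with $\varepsilon_e=1$ on the left of $\omega_0$ and $\varepsilon_e=-1$ on its right. The claim follows with $\zeta_{\omega_0}=\frac12\sum_e\varepsilon_e\bar h_e$.
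\end{proof}

For an invariant signed measure $\kappa$, we set
\[
b(\kappa)=\int b_{\omega_0}\,d\kappa,\qquad \zeta(\kappa)=\int\zeta_{\omega_0}\,d\kappa,\qquad g_\kappa=\int\Lambda(\omega,\cdot)\,d\kappa(\omega).
\]
The first two depend only on $w(\kappa)$. If $\kappa$ has total mass zero, we can choose a $1$-chain $c$ of $\partial_\alpha\cup\partial_\beta$ with $\partial c=b(\kappa)$. The chain $\xi=\zeta(\kappa)+c-\varphi^{-1}c$ is then a cycle carried by the sides of the strips. With $C=c+\int c_\omega\,d\kappa$, Lemma \ref{lem-chain} gives
\begin{equation}\label{eq-C}
\partial C=\kappa,\qquad C-\varphi^{-1}C=\partial g_\kappa+\xi.
\end{equation}
This is an identity between ordinary chains if $\kappa$ is a finite combination of periodic orbits. For diffuse measures, its meaning is given in Lemma \ref{lem-eta}.

\begin{definition}
A \emph{Seifert pair} for $\kappa$ is a pair $(c,u)$, where $c$ is as above and $u$ is a function constant on each strip such that $\partial u=\xi$. Its \emph{potential} is $f=g_\kappa+u$.
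\end{definition}

\begin{lemma}\label{lem-homology}
The class $[\kappa]$ is a linear function of $w(\kappa)$, and it vanishes if and only if $\kappa$ has a Seifert pair. Changing the pair adds a linear function of $[\nu]$ to $\int f\,d\nu$, and every linear function arises in this way.
\end{lemma}

\begin{proof}
The chain complex of $M_\varphi$ is the mapping cone of $\varphi-\mathrm{id}$. Its $2$-chains have the form $c\times[0,1]+\varphi u\times\{0\}$, with boundary
\[
\partial c\times[0,1]+\varphi(\partial u-c+\varphi^{-1}c)\times\{0\}.
\]
Lemma \ref{lem-chain} thus shows that the suspension of a combination $\kappa$ of periodic orbits is homologous to $b(\kappa)\times[0,1]+\varphi\zeta(\kappa)\times\{0\}$. This formula for $[\kappa]$ extends to all $\kappa$ by density of periodic measures.

This cycle bounds if and only if $\partial c=b(\kappa)$ and $\partial u=\zeta(\kappa)+c-\varphi^{-1}c$ for some $(c,u)$. We can move $c$ into $\partial_\alpha\cup\partial_\beta$ by a homology, and $u$ is then constant on strips.

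In the same way, the differences of Seifert pairs are $2$-cycles, and they represent all classes of $\mathrm{H}_2(M_\varphi,\R)$. The intersection of such a cycle with a generic closed orbit is the sum of $u$ along it. Since generic orbits span the weights, Poincar\'e duality gives the last claim.
\end{proof}

\subsection{Extension of the linking number}
For null-homologous $\kappa,\kappa'$ and a potential $f$ of $\kappa$, we define
\begin{equation}\label{eq-lk}
\lk(\kappa,\kappa')=\int f\,d\kappa'=\iint\Lambda\,d\kappa\,d\kappa'+\int u\,d\kappa'.
\end{equation}
By Lemma \ref{lem-homology}, this does not depend on the Seifert pair. We can choose the pair linearly in $w(\kappa)$, so the last term is a bilinear form in the weights.

\begin{proposition}\label{prop-link}
The form $\lk$ is symmetric, is weakly continuous on bounded sets, and depends only on the projections of $\kappa,\kappa'$ to $S$. It is the only continuous extension of the linking number of disjoint null-homologous combinations of generic closed orbits.
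\end{proposition}

\begin{proof}
Continuity follows from Fact \ref{fact-null}, applied to limits of the positive and negative parts.

Let $\kappa,\kappa'$ be combinations of distinct generic periodic orbits. By \eqref{eq-C}, the $2$-chain $Z=C\times[0,1]+\varphi f\times\{0\}$ is bounded by the suspension of $\kappa$. A leaf contains at most one periodic point, so the orbits of $\kappa'$ avoid $C\times[0,1]$. Their intersection number with $Z$ is thus $\int f\,d\kappa'$, and \eqref{eq-lk} is the usual linking number. In particular it is symmetric for such pairs. These pairs realize all pairs of null-homologous weights, and $\Lambda$ is symmetric. Hence the last term of \eqref{eq-lk} is symmetric, and so is $\lk$.

Such pairs are dense: approximate by periodic measures, and correct the weights with a small combination of fixed generic orbits. This gives uniqueness.

Finally, let $\kappa'$ be the difference of the invariant probabilities on two orbits of corners above the same orbit of $\Sigma$. Then $\lk(\kappa,\kappa')$ depends only on $w(\kappa)$, so we can assume that $\kappa$ is a combination of generic periodic orbits. In that case $\lk(\kappa,\kappa')$ is the intersection of $Z$ with the difference of two push-offs of the orbit of $\Sigma$. This difference bounds in a thin solid torus disjoint from $\partial Z$, so the intersection vanishes.
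\end{proof}

\subsection{The connection associated to a measure}
A \emph{staircase} is a path of $S\setminus\Sigma$ made of finitely many horizontal and vertical segments with generic endpoints. Let $\kappa=\mu-\theta$ have total mass zero, where $\mu$ is invariant and gives no mass to $\Sigma$ or to any leaf. With $c$ as above, we define for every staircase $\gamma$
\[
\eta(\gamma)=c\cdot\gamma+\int c_\omega\cdot\gamma\;d\kappa(\omega).
\]
The integrand is defined almost everywhere, and is bounded. Moreover, $\eta$ is bounded on the segments contained in a given rectangle.

\begin{lemma}\label{lem-eta}
\begin{enumerate}
\item If $D$ is a $2$-chain bounded by staircases, then $\eta(\partial D)=-\int D\,d\kappa$.
\item If $\gamma$ goes from $z$ to $z'$, then $\eta(\gamma)-\eta(\varphi\gamma)=g_\kappa(z')-g_\kappa(z)+\xi\cdot\gamma$. For a Seifert pair, this equals $f(z')-f(z)$.
\item Inside an open Markov rectangle, $\eta$ vanishes on horizontal segments. On vertical segments it tends to zero uniformly with their length.
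\end{enumerate}
\end{lemma}

\begin{proof}
For (1), integrate the identity $c'\cdot\partial D=-\int D\,d(\partial c')$, valid for any $1$-chain $c'$ in general position. For (2), intersect the identity of Lemma \ref{lem-chain} with $\gamma$, and integrate against the invariant measure $\kappa$. For (3), only the horizontal parts of the chains $c_\omega$ enter the open rectangle, and they do not if $\omega$ is a corner. On a vertical segment, $|\eta|$ is thus at most the $\mu$-measure of the horizontal band that it spans.
\end{proof}

\section{From equilibrium states to de-Sitter metrics}\label{sec-gibbs}

This section is devoted to the following result.

\begin{proposition}\label{prop-main}
Let $\mu\neq0$ be an invariant measure on $\Omega$ with $[\mu]=[\theta]$, and let $f$ be the potential of a Seifert pair for $\kappa=\mu-\theta$. Assume that $\mu$ maximizes $H(\nu)+\int f\,d\nu$ among invariant measures of the same mass. Then $\mu$ is the area measure of a structure as in Theorem \ref{thmA}.(1), which satisfies \eqref{eq-mult}.
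\end{proposition}

The contribution of $\theta$ to $f$ agrees with a function of $\omega_0$, except on a set which contains no generic point and is negligible for all invariant measures. We may therefore write
\[
f(\omega)=\int\Lambda(\omega',\omega)\,d\mu(\omega')+v(\omega_0).
\]
This function is bounded and depends only on $(\omega_n)_{n\leq0}$. We denote by $S_nf$ its Birkhoff sums, and by $P$ the maximum of $h(\nu)+\int f\,d\nu$ over invariant probabilities.

\subsection{Regularity of the potential}
\begin{lemma}\label{lem-holder}
The potential $f$ is H\"older continuous, and uniformly in $\omega$ and $n$,
\begin{equation}\label{eq-gibbs}
\mu[\omega_0\cdots\omega_{n-1}]\asymp\exp(S_nf(\omega)-nP).
\end{equation}
In particular, $\mu$ has full support and gives no mass to $\Sigma$ or to any leaf.
\end{lemma}

\begin{proof}
Let $\omega,\tilde\omega$ agree at times $-n,\dots,0$. If $\Lambda(\omega',\omega)\neq\Lambda(\omega',\tilde\omega)$, then $\omega'_0\neq\omega_0$, and $\omega'$ lies in the horizontal band coded by $\omega_{-n}\cdots\omega_{-1}$. Up to a $\mu$-negligible set, $\omega'$ then has this same word in its past. Hence
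\begin{equation}\label{eq-var}
|f(\omega)-f(\tilde\omega)|\leq\tfrac12\big(\mu[\omega_{-n}\cdots\omega_{-1}]-\mu[\omega_{-n}\cdots\omega_0]\big),
\end{equation}
where for $n=0$ the first term is the mass of the Markov rectangle.

Along a cylinder of length $n$ these bounds telescope, so the oscillation of $S_nf$ on such a cylinder is at most $\mu(\Omega)/2$. Theorem \ref{thm-BM} therefore applies to the supremum $f_n$ of $S_nf$ on cylinders of length $n$, and gives \eqref{eq-gibbs}.

By \eqref{eq-gibbs}, each one-letter extension of a word carries a definite proportion of its mass. Every word has at least two extensions of some fixed length, so the masses of cylinders decay exponentially. Now \eqref{eq-var} shows that $f$ is H\"older.
\end{proof}

\subsection{Measures on the lightlike leaves}
Theorem \ref{thm-ruelle} now provides, in each Markov rectangle, a measure $\tau$ on heights and measures $\sigma_y$ on the horizontal segments. They have full support and no atoms, and after rescaling we have $d\mu=d\sigma_y(x)\,d\tau(y)$. Putting them end to end, we obtain a measure $\sigma$ on each $\alpha$-leaf and a measure $\tau$ on each $\beta$-leaf which is not a prong. At a point $z$,
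\begin{equation}\label{eq-scale}
\varphi\text{ multiplies }\sigma\text{ by }e^{P-f(z)}\text{ and }\tau\text{ by }e^{f(z)-P}.
\end{equation}
By Lemma \ref{lem-holder}, the connection $\eta$ of Lemma \ref{lem-eta} is defined. It gives the Jacobians of the holonomies of both foliations.

\begin{lemma}\label{lem-hol}
Let $R$ be a rectangle avoiding $\Sigma$, or a Markov rectangle. Let $\gamma_x$ be its vertical segments going from a generic height $y$ to another one $y'$. Let $\gamma^y$ be its horizontal segments going from a generic abscissa $x$ to another one $x'$. Then
\[
d\sigma_{y'}(x)=e^{\eta(\gamma_x)}\,d\sigma_y(x),\qquad d\tau_{x'}(y)=e^{-\eta(\gamma^y)}\,d\tau_x(y).
\]
\end{lemma}

\begin{proof}
In a Markov rectangle, the second identity holds because $\tau$ does not depend on $x$ and $\eta(\gamma^y)=0$. For the first, Theorem \ref{thm-ruelle} and Lemma \ref{lem-eta} show that the logarithm of the Jacobian is
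\[
\sum_{n\geq0}\big(f(\varphi^n(x,y'))-f(\varphi^n(x,y))\big)=\eta(\gamma_x)-\lim_{n\to\infty}\eta(\varphi^n\gamma_x)=\eta(\gamma_x).
\]

In general, \eqref{eq-scale} and Lemma \ref{lem-eta}.(2) show that each identity holds for a family of segments if and only if it holds for its image by $\varphi$. The sets $\varphi^{-n}\partial_\alpha$ and $\varphi^n\partial_\beta$ shrink to $\Sigma$. If $R$ avoids $\Sigma$ and $n$ is large, the generic segments $\varphi^n\gamma_x$ and $\varphi^{-n}\gamma^y$ are thus contained in open Markov rectangles, where we have proved the claim.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop-main}}
\textbf{(a) Charts.} Let $R$ be as in Lemma \ref{lem-hol}, and $(x_0,y_0)$ be a generic point of $R$. Applying this lemma in each piece of the Markov partition which meets $R$, we get $\mu=W\,\sigma_{y_0}\otimes\tau_{x_0}$ on $R$, where
\[
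\log W(x,y)=\eta\big((x,y_0)\to(x,y)\big)-\eta\big((x_0,y)\to(x,y)\big).
\]
This function is bounded. Its mixed increment on a subrectangle $R'$ with generic corners is $\eta(\partial R')=-\mu(R')$.

Lemma \ref{lem-chart} thus embeds $R$ in $\dS$. By its uniqueness part, the transitions between these charts lie in $G$; an element outside of $\PSL$ accounts for a change of sign of $(x,y)$. We obtain a $(G,\dS)$-structure on $S\setminus\Sigma$, with lightlike bi-foliation $(\Fa,\Fb)$ and area measure $\mu$. Since $\varphi$ preserves both, the same uniqueness shows that it is an isometry.

\medskip
\textbf{(b) Singularities.} Let $p\in\Sigma$ have $k$ prongs. Each quadrant at $p$ is a corner of a Markov rectangle, whose chart is defined up to the boundary. The developing map of a punctured neighbourhood of $p$ therefore extends continuously to each closed quadrant. Adjacent quadrants give the same image to $p$, which we may take to be $\oo$. The holonomy around $p$ fixes $\oo$, so $p$ is a conical singularity.

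To compute its angle, take rectangles $R_j$ as in \eqref{eq-angle}. Let $\gamma$ be a positively oriented closed staircase around $p$, with one vertex $z_j$ in each $R_j$. Its side $\gamma_j$ from $z_j$ to $z_{j+1}$ is horizontal for $j$ even and vertical for $j$ odd. Let $\sigma_j$ and $\tau_j$ be the measures of the horizontal and vertical segments crossing $R_j$ through $z_j$.

As the rectangles shrink, Lemma \ref{lem-eta}.(3) and Lemma \ref{lem-hol} give $\log\mu(R_j)=\log\sigma_j+\log\tau_j+o(1)$. By Lemma \ref{lem-eta}.(1) and (3), $\eta$ equals $\eta(\gamma_j)+o(1)$ on all the segments parallel to $\gamma_j$ which go from $R_j$ to $R_{j+1}$. Lemma \ref{lem-hol} then yields
\begin{align*}
\log\tau_j-\log\tau_{j+1}&=\eta(\gamma_j)+o(1)\quad\text{for $j$ even},\\
\log\sigma_{j+1}-\log\sigma_j&=\eta(\gamma_j)+o(1)\quad\text{for $j$ odd}.
\end{align*}
Summing, $\sum_j(-1)^j\log\mu(R_j)=\eta(\gamma)+o(1)$. By Lemma \ref{lem-eta}.(1), this converges to $-\kappa(\{p\})=\theta_p$. The angle at $p$ is thus $\theta_p$.

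\medskip
\textbf{(c) Expansion rates.} Let $\omega$ be a corner above $p$, and let $\varphi^n$ fix every prong of $p$. The cylinder $[\omega_0\cdots\omega_{mn-1}]$ is a vertical band of the Markov rectangle, with a corner at $p$. The map $\varphi^{mn}$ sends it to a band of full width, and acts in the chart as $a^{-mn\ell_p}$. Its area is therefore comparable to $e^{-mn\ell_p}$. Comparing with \eqref{eq-gibbs} gives $\ell_p=P-\frac1nS_nf(\omega)$.

Since $\theta$ and $\mu$ have the same mass, we conclude that
\[
\sum_p\theta_p\ell_p=P\mu(\Omega)-\int f\,d\theta=H(\mu)+\int f\,d(\mu-\theta),
\]
which is \eqref{eq-mult}. \qed

\section{Realization of angles: existence results}\label{sec-exist}

\subsection{Proof of Theorem \ref{thmB}}
The total mass is a linear function of the class, positive on $\mathcal{C}_\varphi\setminus\{0\}$. Hence $\theta$ has positive mass. The invariant measures on $\Omega$ of class $[\theta]$ form a non-empty compact convex set. On this set, $H$ is affine and upper semi-continuous, and the linking term is continuous by Proposition \ref{prop-link}. So $\mathcal{E}_\theta$ has a maximum. Its value depends only on the projection to $S$, so the maximizers on $S$ are the projections of those on $\Omega$.

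Let $\mu$ be a maximizer and $f$ be a potential of $\mu-\theta$. For $\nu$ of class $[\theta]$, differentiate $\mathcal{E}_\theta$ at $\mu$ along the segment from $\mu$ to $\nu$. By symmetry of $\lk$, we get
\begin{equation}\label{eq-EL}
H(\nu)+\int f\,d\nu\leq H(\mu)+\int f\,d\mu.
\end{equation}

It remains to remove the constraint on the class. Let $\Pi$ be the polytope of classes in $\mathcal{C}_\varphi$ having the mass of $\theta$. For $\mathfrak{a}\in\Pi$, let $\Phi(\mathfrak{a})$ be the supremum of $H(\nu)+\int f\,d\nu$ over measures of class $\mathfrak{a}$. This function is finite and concave, and $[\theta]$ lies in the relative interior of $\Pi$. There is thus a linear form $L$ such that $\Phi+L$ is maximal at $[\theta]$.

By Lemma \ref{lem-homology}, we can change the Seifert pair so as to add $L([\nu])$ to $\int f\,d\nu$. Then \eqref{eq-EL} holds for all $\nu$ having the same mass as $\mu$, and Proposition \ref{prop-main} concludes. \qed

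\subsection{Conclusion of the proof of Theorem \ref{thmA}}
Theorem \ref{thmB} shows that (2) implies (1). Conversely, let $\mu$ be the area measure of a structure as in (1), and $\kappa=\mu-\theta$. The measure $\mu$ is finite and invariant, and it gives no mass to leaves.

Parallel transport for the Levi-Civita connection along a closed staircase $\gamma$ multiplies the $\alpha$-direction by a factor $\pm e^{\hol(\gamma)}$. The function $\hol$ is additive on cycles, and invariant by $\varphi$. In a chart where the area form is $W\,ds\,dt$, it is the integral of $-\partial_s\log W\,ds$, and $\partial_s\partial_t\log W=-W$. Along small positive loops around $p\in\Sigma$, it tends to $\theta_p$ by Definition \ref{def-cone}. Stokes' formula thus gives
\[
\hol(\partial D)=-\int D\,d\kappa
\]
for every $2$-chain $D$ bounded by staircases. Taking $D=S$ shows that $\kappa$ has total mass zero.

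We can therefore choose $c$ with $\partial c=b(\kappa)$, and define $\eta$. By Lemma \ref{lem-eta}.(1), $\hol-\eta$ vanishes on boundaries, and defines a class of $\mathrm{H}^1(S,\R)$. Adding a cycle to $c$, we may assume that this class is zero. Then $\eta(\varphi\gamma)=\eta(\gamma)$ for all closed staircases, so $\xi\cdot\gamma=0$ by Lemma \ref{lem-eta}.(2). The cycle $\xi$ is thus a boundary, and $\kappa$ has a Seifert pair. Lemma \ref{lem-homology} gives $[\theta]=[\mu]$.

The cone $\mathcal{C}_\varphi$ is the linear image of the cone of non-negative weights. All the weights of $\mu$ are positive, so $[\mu]$ lies in the relative interior of $\mathcal{C}_\varphi$. Finally, if $1$ is not an eigenvalue of $\varphi$, the total mass identifies $\mathrm{H}_1(M_\varphi,\R)$ with $\R$, and $\mathcal{C}_\varphi$ with $\R_+$. \qed

\section{Applications to three-manifolds}\label{sec-3d}

\subsection{Holonomy of the invariant structures}\label{par-hol}
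We work under the assumptions of Theorem \ref{thmC}. Consider an invariant structure of angle $\theta>0$ at $p$ and of angle zero at the other points of $\Sigma$, and write $\ell=\ell_p$.

The fundamental group of the mapping torus of $S\setminus\Sigma$ acts on the universal cover of $S\setminus\Sigma$, by the lifts of the powers of $\varphi$. These are isometries, so the developing map defines a representation $\rho$ into $G$. The first coordinate of the developing map lifts to the universal cover of $\RP$. This gives a lift $\tilde\rho$ of $\rho$, with values in the group of all lifts of elements of $G$.

The developing map extends continuously to the cone points, so each peripheral subgroup has a fixed point under $\tilde\rho$. Since $\Fa$ is orientable, all the prong numbers are even. A small loop around a point of $\Sigma\setminus\{p\}$ thus has trivial image by $\rho$, and hence by $\tilde\rho$. Both representations therefore descend to $\pi_1(N)=\pi_1(F)\rtimes\Z$, where $F$ is the fiber.

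The image of $\pi_1(F)$ by $\tilde\rho$ lies in $\PSLt$, which projects to $\mathrm{SL}_2(\R)$. Choose any lift in $\mathrm{SL}_2(\C)$ of the image by $\rho$ of the generator of $\Z$. Conjugation by this lift on $\mathrm{SL}_2(\R)$ is covered by conjugation by the corresponding value of $\tilde\rho$. So $\rho$ lifts to $\mathrm{SL}_2(\C)$.

Up to conjugacy, $\rho(\gamma)=\pm a^{\chi(\gamma)}$ on $\pi_1(\partial N)$, for a linear form $\chi$. The curve $\lf$ turns negatively around $p$, so $\chi(\lf)=-\theta$. If the prongs of $p$ have period $n$, the curve $n\ld$ acts as the lift of $\varphi^{-n}$ fixing every quadrant, so $\chi(\ld)=\ell$. Hence
\begin{equation}\label{eq-ker}
\ker\chi=\R\,\big(\ld+\tfrac{\ell}{\theta}\,\lf\big).
\end{equation}
The curve $\lf$ is a product of commutators and has hyperbolic holonomy, so $\rho$ is irreducible.

Writing $\mu=\theta\nu$ with $\nu$ a probability, the functional of Theorem \ref{thmB} is $\theta h(\nu)+\frac{\theta^2}{2}Q(\nu)$. For a maximizer, \eqref{eq-mult} reads
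\begin{equation}\label{eq-ratio}
\frac{\ell}{\theta}=Q(\nu)+\frac{h(\nu)}{\theta}.
\end{equation}

\subsection{Proof of Theorem \ref{thmC}}
We use the fact that the sides of the Newton polygon of the $A$-polynomial give boundary slopes, in the following form.

\begin{theorem}[{\cite[\S\S2--3]{CCGLS}}]\label{thm-CCGLS}
Let $N$ be a compact orientable irreducible three-manifold bounded by a torus, and $\rho_n\colon\pi_1(N)\to\mathrm{SL}_2(\C)$ be representations. Let $\chi_n\in\mathrm{H}^1(\partial N,\R)$ be the logarithm of the modulus of the eigenvalue of $\rho_n$ on a common eigenvector of $\pi_1(\partial N)$. If $\|\chi_n\|\to\infty$ and $\chi_n/\|\chi_n\|\to\chi_\infty$, then $\ker\chi_\infty$ is a rational line, and is the boundary slope of an essential surface.
\end{theorem}

Reversing the orientation of $S$ changes the signs of $\lk$ and of $\lf$, and preserves $\ld$. It is thus enough to treat $q_+$, and the slopes $q>q_+$.

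\medskip
\textbf{(1)} Let $\theta_n\to\infty$, and let $\nu_n$ maximize $h+\frac{\theta_n}{2}Q$. The entropy is bounded, so $Q(\nu_n)\to q_+$. By \eqref{eq-ratio}, $\ell_n/\theta_n\to q_+$. The holonomies lift to $\mathrm{SL}_2(\C)$, with peripheral eigenvalues of modulus $e^{\chi/2}$. Theorem \ref{thm-CCGLS} and \eqref{eq-ker} show that $q_+$ is rational, and that $\ld+q_+\lf$ is a boundary slope.

If we had $q_-=q_+$, then $Q$ would vanish identically. The maximizer would be the measure of maximal entropy, which is a multiple of the flat area $dx\,dy$. This is impossible by \eqref{eq-area}, because $e^{rxy}-1$ is not the product of a function of $x$ and a function of $y$ when $r>0$.

\medskip
\textbf{(2)} Let $q>q_+$ be rational. Consider, for $\theta\geq0$ and $\nu$ an invariant probability, the function
\[
\theta h(\nu)+\tfrac{\theta^2}{2}\big(Q(\nu)-q\big).
\]
It is upper semi-continuous, and tends to $-\infty$ uniformly as $\theta\to\infty$. It is positive when $h(\nu)>0$ and $\theta>0$ is small. It therefore has a maximum at some $(\theta,\nu)$ with $\theta>0$.

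The measure $\theta\nu$ maximizes $\mathcal{E}_{\theta\delta_p}$, so Theorem \ref{thmB} gives an invariant structure. The vanishing of the derivative in $\theta$ reads $h(\nu)+\theta(Q(\nu)-q)=0$, so $\ell/\theta=q$ by \eqref{eq-ratio}.

Since $\varphi$ preserves the orientation of $\Fa$, the representation $\rho$ has values in $\PSL$. By \eqref{eq-ker}, it is trivial on the primitive class of slope $\ld+q\lf$. The image of this class by $\tilde\rho$ is a lift of the identity with a fixed point, and is thus trivial. So $\tilde\rho$ descends to the Dehn filling, and $\rho$ is irreducible by Paragraph \ref{par-hol}. \qed

\subsection{Proof of Theorem \ref{thmD}}
Let $V$ be the three-manifold. By Fried \cite{Fr83} and Brunella \cite{Bru}, a transitive pseudo-Anosov flow has a Birkhoff section. After collapsing each boundary component of the section to a point, the first-return map is a pseudo-Anosov map $\varphi$ of a closed surface $S$. Let $\Sigma$ consist of these points and of the singularities. Outside of the closed orbits coming from $\Sigma$, the flow is orbit equivalent to the suspension of $\varphi$ on $S\setminus\Sigma$. An invariant singular $\dS$-structure thus gives a transverse structure outside of these orbits.

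The cone $\mathcal{C}_\varphi$ is generated by finitely many periodic orbits, the simple cycles of the graph. Add them to $\Sigma$, and let $\theta$ equal $1$ on them and $0$ elsewhere. Then $[\theta]$ lies in the relative interior of $\mathcal{C}_\varphi$, and Theorem \ref{thmA} proves the first claim.

Assume now that the flow is Anosov, $\R$-covered and skewed; contact Anosov flows are such by \cite{Ba01}. We use two facts from \cite[Introduction and \S1.2]{Mar}. The flow has an embedded Birkhoff section with a single boundary component, and every class of $\mathrm{H}_1(V,\Z)$ is represented by a closed orbit.

We can thus take $\Sigma=\{p\}$. The boundary of the section is null-homologous in the complement of the binding, and the meridian of the binding meets the section once. Hence
\[
\mathrm{H}_1(V,\R)=\mathrm{H}_1(M_\varphi,\R)/\R[\delta_p].
\]
Suppose that $[\delta_p]$ is not in the relative interior of $\mathcal{C}_\varphi$. Then some non-zero linear form is non-negative on $\mathcal{C}_\varphi$ and vanishes on $[\delta_p]$. It descends to a non-zero form on $\mathrm{H}_1(V,\R)$ which is non-negative on all closed orbits. This contradicts the second fact. Theorem \ref{thmA} therefore applies to every positive multiple of $\delta_p$. \qed

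\appendix
\section{Classical results on equilibrium states}\label{app}

Let $\Omega$ be the space of bi-infinite paths of a finite directed graph. We assume that its shift $\varphi$ is mixing and has positive entropy. The first result is due to Barreira \cite{Bar} and Mummert \cite{Mum}.

\begin{theorem}\label{thm-BM}
Let $f_n$ be functions depending only on $\omega_0,\dots,\omega_{n-1}$, such that $|f_{n+m}-f_n-f_m\circ\varphi^n|$ is uniformly bounded. The functional $h(\nu)+\lim\frac1n\int f_n\,d\nu$ has a unique maximizer $\nu$ among invariant probabilities. If $P$ is the maximum, then $\nu[\omega_0\cdots\omega_{n-1}]\asymp\exp(f_n(\omega)-nP)$ uniformly.
\end{theorem}

The second one is Ruelle's Perron--Frobenius theorem \cite[Chapter 1]{Bow}, applied to the one-sided shift of pasts. We denote a past $(\omega_n)_{n<0}$ by $y$, a future by $x$, and the concatenation of $y$ with an edge $e$ by $ye$.

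\begin{theorem}\label{thm-ruelle}
Let $f$ be a H\"older function of $(\omega_n)_{n\leq0}$, of pressure $P$. There are a positive H\"older function $\psi$ and a measure $\tau$ on pasts such that
\[
\sum_ee^{f(ye)-P}\psi(ye)=\psi(y),\qquad d\tau(ye)=e^{f(ye)-P}\,d\tau(y).
\]
The unique equilibrium state of $f$ is $d\sigma_y(x)\,d\tau(y)$, where
\[
\sigma_y[e_0\cdots e_{n-1}]=\exp\Big(\sum_{j<n}f(ye_0\cdots e_j)-nP\Big)\,\psi(ye_0\cdots e_{n-1}).
\]
The measures $\tau$ and $\sigma_y$ have full support and no atoms.
\end{theorem}

These formulas give \eqref{eq-scale} directly. If two pasts $y,y'$ end at the same vertex, the ratio of the values of $\psi$ in $\sigma_{y'}/\sigma_y$ tends uniformly to $1$ as $n\to\infty$. Hence
\[
\frac{d\sigma_{y'}}{d\sigma_y}(x)=\exp\sum_{n\geq0}\big(f(\varphi^n(x,y'))-f(\varphi^n(x,y))\big),
\]
which is the formula used in Lemma \ref{lem-hol}.

\end{document}
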